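\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{que}[theorem]{Question}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\He{\mathbb{H}}
\def\CH{\mathbb{C}H}
\def\Lie{\mathcal{L}}

\title{Averages and the optimal pinching of complex hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Optimal pinching is a quasiisometry invariant of negatively curved manifolds. We prove that it equals $-4/9$ for the complex hyperbolic plane, and that for complex hyperbolic spaces it tends to $-1$ as the dimension grows. It is never the pinching $-1/4$ of the symmetric metric, which answers a question of Pansu in the negative.
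\end{abstract}
\maketitle\section{Introduction}

\subsection{From symmetric metrics to optimal pinching}

Call a Riemannian manifold \emph{$b$-pinched} if it is complete and simply connected, with sectional curvature in $[-b^2,-1]$. Complex hyperbolic space $\CH^m$, $m\geq2$, is $2$-pinched. Metrics with many isometries cannot do better. This was shown by Hern\'andez \cite{H} and Yau--Zheng \cite{YZ} for metrics invariant under a cocompact lattice, and by Belegradek--Kapovitch \cite{BK} for metrics invariant under a lattice of the parabolic Heisenberg group.

Now drop all invariance, and set
$$
b(X)=\inf\{b\,;\ X\text{ is quasiisometric to a $b$-pinched manifold}\}.
$$
The number $-1/b(X)^2$ is the \emph{optimal pinching} of $X$. Pansu \cite{P02,P08} computed it for a family of homogeneous spaces, by means of $L^p$ cohomology. His method is not sharp for symmetric spaces, and he raised the following problem, along with its quaternionic and octonionic versions.

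\begin{que}\label{q1}
Is the optimal pinching of $\CH^m$ equal to $-1/4$?
\end{que}

\subsection{What averages detect}

In \cite{PT}, Pansu and Tripaldi study forms on Heisenberg groups through their \emph{averages}, the integrals of their products with closed left-invariant forms, which they estimate with suitable cut-offs. One degree stands out in their work, the one where invariant forms have no primitive of linear growth. That degree also restricts pinching.

Here is a model computation. Let $N$ be a compact quotient of the Heisenberg group of dimension $2m-1$, with contact form $\theta$. Let $T$ be a self-covering of $N$ homotopic to the dilation of ratio $\Lambda$. Assume that the extreme singular values of its differential satisfy $1<\sigma_-$ and $\sigma_+\leq\sigma_-^b$. The form $\beta=\theta\wedge dx_1\wedge\cdots\wedge dx_{m-1}$ is closed, and $T^*$ multiplies its averages by $\Lambda^{m+1}$. The Jacobian of $T$ has mean $\Lambda^{2m}$, and it is at least $|T^*\beta|^{1+(m-1)/(mb)}$. Jensen's inequality gives $b\geq1+\frac1m$. This bound holds in general.

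\begin{prop}\label{lower}
For all $m\geq2$, $b(\CH^m)\geq1+\frac1m$.
\end{prop}

This is essentially known: it follows from the estimates of \cite{P08} and the $L^p$ cohomology of $\CH^m$. We include a short proof. Our main point is that the truth lies at or near this bound, and far from $2$.

\subsection{The complex hyperbolic plane}

\begin{theorem}\label{plane}
For every $b>\frac32$, $\CH^2$ carries a smooth $b$-pinched metric which is biLipschitz to the symmetric one. Hence $b(\CH^2)=\frac32$, and the optimal pinching of $\CH^2$ is $-4/9$.
\end{theorem}

The value $-1/4$ was announced for $\CH^2$ in the preprint \cite{P09}, on the basis of the multiplicative structure of $L^p$ cohomology. Theorem \ref{plane} contradicts that announcement. Its proof, which uses only Sections \ref{metrics} and \ref{special}, relies on explicit formulae and on Gray's stability theorem.

\subsection{Higher dimensions}

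\begin{que}
Does the optimal pinching of $\CH^m$ at least stay away from $-1$?
\end{que}

\begin{theorem}\label{higher}
Let $m\geq3$. For every $b>1+\frac1{m-1}$, $\CH^m$ carries a smooth $b$-pinched metric which is biLipschitz to the symmetric one.
\end{theorem}

\begin{cor}
The answer to Question \ref{q1} is negative for every $m\geq2$. The optimal pinching of $\CH^m$ is $-1+\frac2m+O(m^{-2})$.
\end{cor}

To our knowledge, no upper bound better than $b(\CH^m)\leq2$ was available in any dimension. For $m\geq3$, we do not locate $b(\CH^m)$ within $[1+\frac1m,1+\frac1{m-1}]$. We do not treat the quaternionic and octonionic spaces.

\subsection{Methods}

A self-covering $T$ as above produces a pinched metric on its mapping telescope, which is biLipschitz to $\CH^m$. The dilation itself yields $b=2$, because it stretches the centre twice as fast as horizontal vectors. So we split it into several dilations, and insert between them diffeomorphisms which turn the directions stretched most into horizontal ones.

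When $m\geq3$, this amounts to deforming the contact form until it vanishes along a foliation containing the centre. We add rapidly oscillating terms to it. The resulting error in the contact condition can be integrated away provided its average vanishes, and this dictates the amplitude. The device is a variant of Nash's twist \cite{N}, which was adapted to contact forms by D'Ambra \cite{DA}. Related flexibility is displayed by the H\"older maps of Wenger and Young \cite{WY}.

When $m=2$, the central circles can be made horizontal only outside finitely many tubes; such configurations occur in Giroux's study of circle bundles \cite{Gi}. The remedy is a logarithmic cut-off, similar to the one which expresses parabolicity in \cite{PT}. Used as a radial profile in the plane, it expands the tubes by a factor $\mu$ with conformal distortion $O(\log\mu)$. This cost is invisible in the exponents.

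\subsection{Organization of the paper}

Section \ref{averages} contains the proof of Proposition \ref{lower}. Section \ref{metrics} turns pinched maps into pinched metrics. The deformation of contact forms is carried out in Section \ref{foliations}. Theorems \ref{higher} and \ref{plane} are proven in Sections \ref{generic} and \ref{special}.

\section{Averages bound the pinching from below}\label{averages}

\subsection{Notation}

Throughout, $n=m-1$. The Heisenberg group $\He$ is $\R^{2n}\times\R$ with multiplication
$$
(x,y,z)(x',y',z')=\big(x+x',\,y+y',\,z+z'-\tfrac12(x\cdot y'-y\cdot x')\big).
$$
The contact form $\theta=dz+\frac12\sum(x_i\,dy_i-y_i\,dx_i)$ and the metric $g=\sum(dx_i^2+dy_i^2)+\theta^2$ are left-invariant. We write $Z=\partial_z$. Tangent spaces are identified with each other by left translations, so $\ker\theta$ is a fixed symplectic space $\R^{2n}=\C^n$, whose vectors are called horizontal. The dilations are $\delta_\mu(x,y,z)=(\mu x,\mu y,\mu^2z)$. In horospherical coordinates, the metric of $\CH^m$ is biLipschitz to
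$$
dt^2+\delta_{e^t}^*g\quad\text{on }\He\times\R .
$$

Let $\Gamma_0=\Z^{2n}\times\frac12\Z$. The letter $\Gamma$ stands for one of the lattices $\delta_q\Gamma_0$, $q\geq1$ an integer, and $N=\Gamma\backslash\He$. Integer dilations map $\Gamma$ into itself. Isotopies start at the identity. An isotopy of $N$ is identified with its lift to $\He$, which commutes with $\Gamma$.

\subsection{Closed forms in the middle degree}

\begin{lemma}\label{forms}
There are smooth closed $m$-forms $\omega_1,\omega_2$ on $\CH^m$, supported in the product of a compact subset of $\He$ with $[0,\infty)$, such that $|\omega_i|\leq Ce^{-(m+1)t}$, and such that $\omega_1\wedge\omega_2$ has compact support and nonzero integral.
\end{lemma}

\begin{proof}
We use Rumin's correction \cite{R}. Multiplication by $d\theta$ is an isomorphism from $(n-1)$-forms to $(n+1)$-forms on $\ker\theta$. So for each $n$-form $\alpha$ on $\He$, there is a unique form $\bar\alpha=\alpha+\theta\wedge\gamma$ such that $\theta\wedge d\bar\alpha=0$. It equals $\alpha$ wherever $\theta\wedge d\alpha=0$.

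The form $\beta=\theta\wedge dx_1\wedge\cdots\wedge dx_n$ has the primitive $(z+\frac12x\cdot y)\,dx_1\wedge\cdots\wedge dx_n$. Let $\alpha_2$ be compactly supported and equal to this primitive on a ball. Let $\alpha_1=u\,dy_1\wedge\cdots\wedge dy_n$, where $u$ is supported in that ball and $\int u\neq0$. Then $\int\bar\alpha_1\wedge d\bar\alpha_2$ is the average $\int\alpha_1\wedge\beta$, which is not zero.

Set $\omega_i=d(\chi(t)\bar\alpha_i)$, where $\chi=0$ for $t\leq0$ and $\chi=1$ for $t\geq1$. For $t\geq1$, $\omega_i=d\bar\alpha_i$ is divisible by $\theta$, so $|\omega_i|\leq Ce^{-(n+2)t}$ and $\omega_1\wedge\omega_2=0$. By Stokes' formula, $\int\omega_1\wedge\omega_2=\pm\int_\He\bar\alpha_1\wedge d\bar\alpha_2$.
\end{proof}

\subsection{Proof of Proposition \ref{lower}}

Let $M$ be $b$-pinched and quasiisometric to $\CH^m$. Partitions of unity and centres of mass provide a smooth Lipschitz quasiisometry $f:M\to\CH^m$ with a continuous quasi-inverse. Geodesic homotopies show that $f$ is a proper homotopy equivalence. So $\dim M=2m$, $f$ has degree $\pm1$, and the forms $\eta_i=f^*\omega_i$ satisfy $\int\eta_1\wedge\eta_2\neq0$.

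The volume element of $\CH^m$ grows like $e^{2mt}$, and preimages of unit balls under $f$ have bounded volume. Hence $\eta_i\in L^p$ for all $p>\frac{2m}{m+1}$. Suppose that $b<1+\frac1m$. Then we can choose $p$ with
$$
\frac{2m}{m+1}<p<1+\frac{m-1}{mb}.
$$
Note that $p<2$, so $\eta_2\in L^{p'}$, where $p'$ is the dual exponent.

We integrate $\eta_1$ as in \cite{P08}. Let $V$ be the gradient of a Busemann function of $M$, and $\varphi_s$ its flow, which is $C^1$. For $s\geq0$, $D\varphi_s$ has one singular value equal to $1$, and the others lie in $[e^s,e^{bs}]$, see \cite{HI}. Let $J_m$ be the product of the $m$ largest ones, and $J$ the Jacobian. Then $J_m^p/J\leq e^{-cs}$, where $c=m-1-(p-1)mb>0$. Therefore $\|\varphi_s^*\eta_1\|_p\leq e^{-cs/p}\|\eta_1\|_p$. It follows that $\phi=-\int_0^\infty\iota_V\varphi_s^*\eta_1\,ds$ converges in $L^p$, and that $d\phi=\eta_1$ in the sense of distributions.

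Let $\xi$ be a compactly supported cut-off, equal to $1$ on a ball $B(R)$, with $0\leq\xi\leq1$ and $|d\xi|\leq1$. Then
$$
\Big|\int\xi\,\eta_1\wedge\eta_2\Big|=\Big|\int d\xi\wedge\phi\wedge\eta_2\Big|\leq C\,\|\phi\|_p\,\|\eta_2\|_{L^{p'}(M\setminus B(R))}.
$$
Letting $R\to\infty$, we get $\int\eta_1\wedge\eta_2=0$, a contradiction.\qed

\section{From pinched maps to pinched metrics}\label{metrics}

\begin{defin}
A diffeomorphism $T$ of $\He$ is \emph{admissible} if $T=\delta_\Lambda\circ\Phi^1$, where $\Lambda\geq2$ is an integer and $(\Phi^\tau)_{\tau\in[0,1]}$ is an isotopy of $N$. Let $\sigma_-(p)$ and $\sigma_+(p)$ be the smallest and largest singular values of $D_pT$ with respect to $g$. We call $T$ \emph{$b$-pinched} if it is admissible and
$$
1<\sigma_-(p),\qquad\sigma_+(p)\leq\sigma_-(p)^b\qquad\text{for all }p\in\He .
$$
\end{defin}

The condition is pointwise, so the rate of expansion may depend on $p$. This will matter in Section \ref{special}. Note that $T^*g$ and $\sigma_\pm$ are $\Gamma$-invariant, and that powers of a $b$-pinched map are $b$-pinched.

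\begin{prop}\label{telescope}
If there is a $b$-pinched map, then for every $b'>b$, $\CH^m$ carries a smooth $b'$-pinched metric which is biLipschitz to the symmetric one.
\end{prop}

\begin{proof}
Fix $b_1\in(b,b')$ and $\epsilon>0$. Fix a smooth function $\rho:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$, with $0\leq\rho'\leq1+\epsilon$. Let $T$ be $b$-pinched. Choose a smooth $\Gamma$-invariant function $\ell$ with $\frac b{b_1}\log\sigma_-\leq\ell\leq\log\sigma_-$. Replacing $T$ with a power, we may assume that $\ell\geq1$ and $(b_1-1)\|\rho''\|_\infty\leq\epsilon\ell$. Write
$$
T^*g=g\big(e^{2\ell(1+B)}\cdot,\cdot\big).
$$
Then $B$ is a smooth field of symmetric endomorphisms, with eigenvalues $B_i\in[0,b_1-1]$.

\emph{The metric.} For $(p,u)\in\He\times[0,1]$ and a large constant $A$, set
$$
h=u+(\ell-1)\rho(u),\qquad g_u=g\big(e^{2h+2\ell\rho(h/\ell)B}\cdot,\cdot\big),\qquad G_A=(\partial_uh)^2du^2+A^2g_u .
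$$
Near $u=0$, $G_A=du^2+A^2e^{2u}g$. Near $u=1$, $G_A=du^2+A^2e^{2(u-1)}T^*g$. Take copies of the slab $(\He\times[0,1],G_A)$ indexed by $k\in\Z$, and glue $(p,1,k)$ to $(Tp,0,k+1)$. We obtain a smooth Riemannian manifold $M$.

The formula
$$
(p,u,k)\mapsto\big(\delta_\Lambda^{-k}\Phi^{\rho(u)}(p),\ (k+u)\log\Lambda\big)
$$
is compatible with the gluing, and defines a diffeomorphism $M\to\He\times\R$. The pull-back of $dt^2+\delta_{e^t}^*g$ is the same on all slabs. Like $G_A$, it is $\Gamma$-invariant on each of them. By compactness of $N\times[0,1]$, the diffeomorphism is biLipschitz. In particular, $M$ is complete.

\emph{Its curvature.} Fix $p_0\in\He$ and use the coordinates $q=A(p-p_0)$. The coefficients of $G_A$ at $(q,u)$ are those of $G_1$ at $(p_0+q/A,u)$. As $A\to\infty$, their $2$-jets along $q=0$ converge to those of the metric with coefficients frozen at $p_0$. The convergence is uniform for $p_0$ in a fundamental domain of $\Gamma$.

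Diagonalize $B(p_0)$ and take $h$ as a coordinate. The frozen metric becomes
$$
dh^2+\sum_ie^{2f_i(h)}dq_i^2,\qquad f_i(h)=h+\ell\rho(h/\ell)B_i .
$$
Its curvature operator is diagonal, with eigenvalues $-f_i'f_j'$ for $i\neq j$, and $-(f_i')^2-f_i''$. We have $1\leq f_i'\leq(1+\epsilon)b_1$ and $|f_i''|\leq\epsilon$. So for large $A$, the sectional curvature of $M$ lies in $[-(1+\epsilon)^2b_1^2-2\epsilon,\,-1+2\epsilon]$. If $\epsilon$ is small, a constant multiple of the metric is $b'$-pinched.
\end{proof}

\section{Isotropic foliations containing the centre}\label{foliations}

Let $P$ be a closed manifold of parameters. Let $X_1,\ldots,X_n:P\to\ker\theta$ be smooth maps which, at each $\pi\in P$, form a basis of a Lagrangian subspace. We regard them as commuting vector fields on $N$, depending on $\pi$. Fix $j$ with $0\leq j\leq n-2$, and let $F$ be the span of $X_1,\ldots,X_j$. In this section, all objects depend smoothly on $\pi$, and $d$ is the differential along $N$.

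\begin{prop}\label{isotropic}
There is a smooth family $(\psi^\tau_\pi)$ of isotopies of $N$ such that $D\psi_\pi^1$ maps $F\oplus\R Z$ into $\ker\theta$ at every point.
\end{prop}

We use Gray's theorem \cite[Theorem 2.2.2]{Ge}: for a smooth path $\vartheta_\tau$ of contact forms on a closed manifold, there is an isotopy such that $(\psi^\tau)^*\vartheta_0$ is proportional to $\vartheta_\tau$. The isotopy given by Moser's method depends smoothly on parameters. So it is enough to join $\theta$, through contact forms, to a form which vanishes on $F\oplus\R Z$.

For a $1$-form $\sigma$, we write $\|\sigma\|_F=\sup_{P\times N}\big(|\sigma|+\sum_{i\leq j}|\Lie_{X_i}\sigma|\big)$.

\subsection{Oscillations with vanishing average}

\begin{lemma}\label{step}
Let $\vartheta$ be a contact form vanishing on $F$. Let $U\subset P\times N$ be an open ball and $\phi$ a smooth function on $U$. Assume that $d\phi$ vanishes on $F$, that $Z\phi\neq0$, and that
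\begin{equation}\label{indep}
d\phi,\ \vartheta,\ \Lie_{X_1}\vartheta,\ \ldots,\ \Lie_{X_j}\vartheta\quad\text{are linearly independent at each point of }U.
\end{equation}
Let $f\in C^\infty_c(U)$ and $\epsilon>0$. Then $\vartheta$ can be joined through contact forms to a form $\vartheta'$ such that $\vartheta'-\vartheta-f\,d\phi$ vanishes on $F\oplus\R Z$ and $\|\vartheta'-\vartheta-f\,d\phi\|_F<\epsilon$.
\end{lemma}

\begin{proof}
Write $\omega=d\vartheta$ and $\Omega=\vartheta\wedge\omega^{n-1}$. The sign $\equiv$ denotes equality of restrictions to the level sets of $\phi$ in $N$.

\emph{Linear algebra.} Let the vector field $W$ span the kernel of $\omega$ on $\ker\vartheta\cap\ker d\phi$. On level sets, $\Omega$ does not vanish, its kernel is $\R W$, and $\iota_W\omega$ is a multiple of $\vartheta$. In particular, a $1$-form $\eta$ satisfies $\eta\wedge\Omega\equiv0$ if and only if $\eta(W)=0$.

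Since $F$ is integrable and $\vartheta$ vanishes on it, $F$ is isotropic for $\omega$. Since $\iota_{X_i}\omega=\Lie_{X_i}\vartheta$, assumption \eqref{indep} implies that $W\notin F$. So $F\oplus\R W$ is an isotropic subbundle of $\ker\vartheta$, of rank $j+1\leq n-1$. As $U$ is contractible, its symplectic orthogonal has sections $u,v$ with $\omega(u,v)=1$. They lie in $\ker d\phi$, being orthogonal to $W$. Set
$$
\eta_u=\iota_u\omega-\frac{\omega(u,Z)}{Z\phi}\,d\phi ,
$$
and define $\eta_v$ likewise. These forms vanish on $F$, $W$ and $Z$. Computing in a symplectic basis of $(\ker\vartheta\cap\ker d\phi)/\R W$ which starts with $u,v$, one finds $(n-1)\,\vartheta\wedge\eta_u\wedge\eta_v\wedge\omega^{n-2}\equiv\Omega$.

Choose $\chi\in C_c^\infty(U)$ with $\chi f=f$. Put $\gamma_1=\chi\eta_u$, $\gamma_2=2f\eta_v$ and $\Theta=\gamma_1\wedge\gamma_2$. Then
\begin{align}
(n-1)\,\vartheta\wedge\Theta\wedge\omega^{n-2}&\equiv2f\,\Omega,\label{e1}\\
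n\,\Theta\wedge\omega^{n-1}&\equiv2f\,\omega^n,\label{e2}\\
(n-1)\,\vartheta\wedge d\Theta\wedge\omega^{n-2}&\equiv-\tfrac2n f\,\omega^n-2\,df\wedge\Omega .\label{e3}
\end{align}
Indeed, \eqref{e2} is an identity in top degree, and its contraction with $W$ is a multiple of \eqref{e1}. To get \eqref{e3}, differentiate \eqref{e1} and use \eqref{e2}.

\emph{The deformation.} Introduce a variable $s\in\R/2\pi\Z$, and set $\gamma=\gamma_1\cos s+\gamma_2\sin s$. A dot denotes $\partial_s$, and $d\gamma$ is taken at fixed $s$. Let $\kappa$ be another $s$-dependent $1$-form with compact support in $U$, to be chosen below. For $t\in[0,1]$ and small $a>0$, define
$$
\vartheta_t=\vartheta+t^2f\,d\phi+ta\,\gamma+t^2a^2\kappa,\qquad\text{evaluated at }s=\phi/a^2 .
$$
Then
$$
d\vartheta_t=\omega+d\phi\wedge\big(ta^{-1}\dot\gamma+t^2\dot\kappa-t^2df\big)+ta\,d\gamma+O(a^2).
$$
The factor $d\phi$ occurs at most once in a nonzero product. Hence
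\begin{equation}\label{expansion}
\vartheta_t\wedge(d\vartheta_t)^n=\vartheta\wedge\omega^n+d\phi\wedge\Big(nta^{-1}\dot\gamma\wedge\Omega+t^2\big(n\dot\kappa\wedge\Omega+R\big)\Big)+O(a),
\end{equation}
where
$$
R=f\,\omega^n-n\,df\wedge\Omega-n\,\gamma\wedge\dot\gamma\wedge\omega^{n-1}-n(n-1)\,\vartheta\wedge\dot\gamma\wedge d\gamma\wedge\omega^{n-2}.
$$
The term in $a^{-1}$ vanishes, because $\dot\gamma(W)=0$.

\emph{The average.} We have $\gamma\wedge\dot\gamma=\Theta$, and the mean of $\dot\gamma\wedge d\gamma$ over $s$ is $\frac12d\Theta$. By \eqref{e2} and \eqref{e3}, the mean of $R$ restricts on level sets to
$$
f\,\omega^n-n\,df\wedge\Omega-2f\,\omega^n+\big(f\,\omega^n+n\,df\wedge\Omega\big)=0 .
$$
Since $W\notin F$ and $Z\phi\neq0$, there is a $1$-form $\nu$ on $U$ which vanishes on $F\oplus\R Z$, with $\nu(W)=1$. Write $R\equiv-n\,r\,\nu\wedge\Omega$. The function $r$ has compact support and mean zero in $s$. So $\kappa=(\int_0^sr)\,\nu$ is periodic in $s$, and $n\dot\kappa\wedge\Omega+R\equiv0$.

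With this choice, \eqref{expansion} reads $\vartheta_t\wedge(d\vartheta_t)^n=\vartheta\wedge\omega^n+O(a)$. For small $a$, all the $\vartheta_t$ are contact forms. Take $\vartheta'=\vartheta_1$. The form $a\gamma+a^2\kappa$ vanishes on $F\oplus\R Z$. Its norm $\|\cdot\|_F$ is $O(a)$, because $X_i\phi=0$ for $i\leq j$.
\end{proof}

\subsection{A path to be followed}

Say that a $1$-form $\sigma$ is \emph{regular} if it vanishes on $F$, and if $\sigma,\Lie_{X_1}\sigma,\ldots,\Lie_{X_j}\sigma$ are independent at each point. A regular form need not be a contact form.

\begin{lemma}\label{path}
There is a smooth path $(\sigma_\tau)_{\tau\in[0,1]}$ of regular forms with $\sigma_0=\theta$ and $\sigma_1(Z)=0$.
\end{lemma}

\begin{proof}
The forms $\eta_i=\iota_{X_i}d\theta$, $i\leq n$, are independent and vanish on $F\oplus\R Z$. They satisfy $\Lie_{X_i}\theta=\eta_i$ and $\Lie_{X_l}\eta_i=0$. Let $\alpha:\R\to\R$ be smooth, zero near $(-\infty,0]$, with $\cos\alpha(1)=0$. For a map $h:P\times N\times\R\to\R^{j+1}$, set
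$$
\sigma_\tau=\cos\alpha(\tau)\,\theta+\sin\alpha(\tau)\,\eta_{j+2}+\sum_{i\leq j+1}h_i\,\eta_i .
$$
Let $(e_l)$ be the standard basis of $\R^{j+1}$. The form $\sigma_\tau$ is regular as soon as
\begin{equation}\label{relation}
\text{the vectors }\cos\alpha(\tau)\,e_l+X_lh,\quad l=1,\ldots,j,\quad\text{are independent}.
\end{equation}
It remains to solve \eqref{relation} with $h=0$ for $\tau\leq0$. If $j=0$, take $h=0$.

For $j\geq1$, we use Gromov's convex integration theorem (\cite[\S2.4.3]{Gr}, \cite[Theorem 18.4.1]{EM}). It states that if an open and ample first order relation has a formal solution which is a true solution near a closed set, then it has a true solution which agrees with it near that set. A relation is ample if, whenever the value of $h$ and its derivative along a hyperplane are fixed, every component of the set of allowed transverse derivatives has full convex hull.

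The relation \eqref{relation} is open. If the hyperplane contains $F$, the allowed set is empty or the whole space. Otherwise, choose a basis of $F$ with $j-1$ vectors in the hyperplane. The allowed set is then empty or the complement of an affine subspace of codimension $2$. So \eqref{relation} is ample. A formal solution is given by the value $h=0$ and the formal derivatives $X_lh=(1-\cos\alpha)\,e_l$, extended by zero on a complement of $F$. It is a true solution near $\{\tau\leq0\}$.
\end{proof}

\subsection{Proof of Proposition \ref{isotropic}}

Call $\tau\in[0,1]$ \emph{good} if, for every $\epsilon>0$, $\theta$ can be joined through contact forms to a form $\vartheta$ which agrees with $\sigma_\tau$ on $F\oplus\R Z$ and satisfies $\|\vartheta-\sigma_\tau\|_F<\epsilon$. Clearly $0$ is good, and we need $1$ to be good. It suffices to show that goodness is locally constant.

Fix $\tau_0$. The annihilator of $F$ has rank $2n+1-j$. It contains two proper subbundles: the covectors vanishing on $Z$, and the span of $\sigma_{\tau_0}$ and the $\Lie_{X_i}\sigma_{\tau_0}$. At each point it has a basis which avoids both. Since $F$ is integrable, this basis consists of differentials of local functions which are constant along $F$.

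By compactness and a partition of unity, we get finitely many such functions $\phi_1,\ldots,\phi_L$, defined on balls $U_l$, and a number $\epsilon_0>0$, with the following properties.
\begin{enumerate}
\item One has $Z\phi_l\neq0$, and \eqref{indep} holds on $U_l$ for $\phi_l$ and every $\vartheta$ with $\|\vartheta-\sigma_{\tau_0}\|_F<\epsilon_0$.
\item Every form $\eta$ vanishing on $F$ can be written $\sum f_l\,d\phi_l$, with $f_l\in C^\infty_c(U_l)$ and $\sum\|f_l\,d\phi_l\|_F\leq C\|\eta\|_F$.
\end{enumerate}

Let $\tau,\tau'$ be so close to $\tau_0$ that $\|\sigma_\tau-\sigma_{\tau_0}\|_F+C\|\sigma_{\tau'}-\sigma_\tau\|_F<\epsilon_0/2$, and assume that $\tau$ is good. Start from a contact form which approximates $\sigma_\tau$ as in the definition. Decompose $\eta=\sigma_{\tau'}-\sigma_\tau$, and add its $L$ terms one at a time with Lemma \ref{step}. If all errors are small, the intermediate forms stay within $\epsilon_0$ of $\sigma_{\tau_0}$. They vanish on $F$, so the lemma applies at each stage. Thus $\tau'$ is good.\qed

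\section{Pinched maps: generic case}\label{generic}

In this section $n\geq2$. We apply Proposition \ref{isotropic} repeatedly. The foliation made horizontal at one scale serves as $F$ at the next one.

\subsection{Completing frames}

\begin{lemma}\label{frames}
Let $P$ be a power of $N$. Let $X_1,\ldots,X_j:P\to\ker\theta$, $j<n$, be smooth and form a basis of an isotropic subspace at each point. After replacing $\Gamma$ with some $\delta_q\Gamma$, they can be completed into a smooth family of bases of Lagrangian subspaces.
\end{lemma}

\begin{proof}
The $X_i$ are independent over $\C$. Let $E\to P$ be the Hermitian complement of their complex span, of rank $r=n-j$. A unitary frame of $E$ provides the missing vectors, so we must trivialize $E$ on a finite cover.

The bundle $E$ is stably trivial, so its Chern classes vanish. Its classifying map therefore lifts to the homotopy fibre $Y$ of $(c_1,\ldots,c_r):BU(r)\to\prod_{i\leq r}K(\Z,2i)$. The latter map is a rational equivalence and an isomorphism on $\pi_2$. So $Y$ is simply connected, with finite homotopy groups.

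The successive obstructions to contracting $P\to Y$ lie in the groups $H^i(P;\pi_iY)$. The manifold $P$ is aspherical, and its fundamental group is finitely generated nilpotent. For such a group, every cohomology class with finite coefficients comes from a finite quotient \cite[I.2.6]{S}. So each obstruction dies in a finite cover. Finally, every subgroup of finite index in a power of $\Gamma$ contains the same power of some $\delta_q\Gamma$.
\end{proof}

We now define, for $0\leq j\leq n-1$, framed isotropic $j$-planes $F_j(\pi)\subset\ker\theta$, depending on $\pi\in N^j$. Start with $F_0=0$. Given $F_j$ with $j\leq n-2$, Lemma \ref{frames} and Proposition \ref{isotropic} provide isotopies $\psi^\tau_{j,\pi}$ of $N$. For $(\pi,q)\in N^j\times N$, set
\begin{equation}\label{next}
F_{j+1}(\pi,q)=D_q\psi^1_{j,\pi}\big(F_j(\pi)\oplus\R Z\big),
\end{equation}
with the image frame. This plane is horizontal. It is isotropic: the form $(\psi^1_{j,\pi})^*\theta$ vanishes on the integrable distribution $F_j(\pi)\oplus\R Z$, hence so does its differential. Whenever $\Gamma$ is made smaller, earlier objects are lifted to the cover. From now on $\Gamma$ and all these objects are fixed.

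\subsection{Composing with dilations}

\begin{prop}\label{maps}
For all large integers $\mu$ and $1\leq k\leq n$, there is an admissible map $T_k$ whose singular values all lie in $[\mu^k/C,\,C\mu^{k+1}]$, with $C$ independent of $\mu$.
\end{prop}

\begin{proof}
Let $T_0$ be the identity and $T_1=\delta_\mu$. Write $\pi_k(p)=(T_1p,\ldots,T_kp)\in N^k$. We construct admissible maps $T_k$, with $\Lambda=\mu^k$, such that
\begin{enumerate}
\item[(a)] $\|D(T_{k-1}\circ T_k^{-1})\|\leq C/\mu$;
\item[(b)] for each unit vector $v$ at $p$, $DT_k(v)=w+O(\mu^k)$, where $w\in F_{k-1}(\pi_{k-1}(p))\oplus\R Z$ and $|w|\leq C\mu^{k+1}$.
\end{enumerate}
These properties imply the statement, and they hold for $k=1$.

Assume them up to some $k\leq n-1$, and set
$$
\Psi^\tau(q)=\psi^\tau_{k-1,\ \pi_{k-1}(T_k^{-1}q)}(q),\qquad T_{k+1}=\delta_\mu\circ\Psi^1\circ T_k .
$$
By (a), the parameter $\pi_{k-1}\circ T_k^{-1}$ has derivative $O(1/\mu)$. Hence $D\Psi^\tau=D\psi^\tau+O(1/\mu)$, where $D\psi^\tau$ is taken at a frozen parameter. For large $\mu$, $D\Psi^\tau$ and its inverse are thus bounded independently of $\mu$. The maps $\Psi^\tau$ commute with the lattice $\delta_\mu^k\Gamma$. They induce coverings of the quotient which are homotopic to the identity, so they form an isotopy. Since $\delta_\mu^{-k}\Psi^\tau\delta_\mu^k$ commutes with $\Gamma$, the map $T_{k+1}$ is admissible. It satisfies (a).

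By (b), $D\Psi^1DT_k(v)=w'+O(\mu^k)$, where $w'=D\psi^1(w)$. By \eqref{next}, $w'$ lies in $F_k(\pi_k(p))$, so it is horizontal. Applying $\delta_\mu$, we get
$$
DT_{k+1}(v)=\mu w'+O(\mu^{k+2})\,Z+O(\mu^{k+1}).
$$
This is (b) for $k+1$.
\end{proof}

\textbf{Proof of Theorem \ref{higher}.} Let $b>\frac{n+1}n=1+\frac1{m-1}$. For large $\mu$, the map $T_n$ is $b$-pinched. Apply Proposition \ref{telescope}.\qed

\section{Pinched maps: special case}\label{special}

Now $n=1$ and $\Gamma=\Gamma_0$. The manifold $N$ is a circle bundle over the torus $\C/\Z^2$, on which we use the coordinate $\zeta=x+iy$. Lemma \ref{step} is not available. We replace it with a theta function.

\subsection{Horizontal fibres outside tubes}

\begin{lemma}\label{tubes}
There is a finite subset $S$ of the torus with the following property. For every small $r>0$, there is an isotopy $\psi^\tau$ of $N$ such that $D\psi^1(Z)$ is horizontal at all points lying over the complement of the $r$-neighbourhood of $S$.
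\end{lemma}

\begin{proof}
Let $X=\partial_x+\frac y2\partial_z$ and $Y=\partial_y-\frac x2\partial_z$ be the horizontal left-invariant fields, so that $X+iY=2\partial_{\bar\zeta}-\frac i2\zeta\,\partial_z$. The function $s_0=\exp(4\pi iz-\pi|\zeta|^2)$ satisfies
$$
(X+iY)s_0=0,\qquad Zs_0=4\pi i\,s_0 .
$$
It is invariant under the centre of $\Gamma$. Let $s$ be the sum of its left translates by $\Gamma$ modulo the centre. This is a smooth function on $N$ which satisfies the same equations, and $s(0)=\sum_{v\in\Z^2}e^{-\pi|v|^2}>0$. The quotient $s/s_0$ is an entire function of $\zeta$. So $s$ vanishes only over a finite set $S$.

We have $ds=(Xs)\,d\zeta+4\pi is\,\theta$. Write $s\,d\zeta=\alpha+i\alpha'$, with $\alpha,\alpha'$ real. Then $d\alpha=-4\pi\,\theta\wedge\alpha'$ and $\alpha\wedge\alpha'=|s|^2d\theta$. For a function $f$ on the torus and a constant $c$, the form $\vartheta=f\theta+c\alpha$ therefore satisfies
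\begin{equation}\label{contact}
\vartheta\wedge d\vartheta=\big(f^2+4\pi c^2|s|^2\big)\,\theta\wedge d\theta+c\,\alpha\wedge df\wedge\theta .
\end{equation}
In particular, $\theta+c\alpha$ is a contact form for all $c$.

Let $\chi$ be equal to $1$ near $S$ and supported in the $r$-neighbourhood of $S$. Put $f_\tau=1-\tau+\tau\chi$. Near $S$, $f_\tau=1$. Elsewhere, $|s|$ is bounded below. By \eqref{contact}, if $c$ is large, $f_\tau\theta+c\alpha$ is a contact form for all $\tau\in[0,1]$. So $\theta$ is joined through contact forms to $\chi\theta+c\alpha$, which takes the value $\chi$ on $Z$. Gray's theorem gives an isotopy such that $(\psi^1)^*\theta$ is proportional to this form.
\end{proof}

Fix $r$ so that the closed discs of radius $3r$ centred on $S$ are embedded and disjoint, and fix $\psi=\psi^1$. Below, $\mu$ is a large integer, and constants do not depend on it.

\subsection{A logarithmic cut-off}

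Let $\varrho_0=3r/(2\mu)$. Define a homeomorphism $h$ of $[0,3r]$ by
$$
h(\varrho)=
\begin{cases}
\mu\varrho&\text{if }\varrho\leq\varrho_0,\\[2pt]
\dfrac{3r}2+\dfrac r2\,\dfrac{\log(\varrho/\varrho_0)}{\log(2r/\varrho_0)}&\text{if }\varrho_0\leq\varrho\leq2r,\\[8pt]
\varrho&\text{if }\varrho\geq2r.
\end{cases}
$$
Round off its two corners on very short intervals, keeping $h'$ between its one-sided values up to a factor $2$. The function $\lambda=h(\varrho)/\varrho$ then satisfies
\begin{equation}\label{lambda}
\frac1C\leq\lambda\leq C\mu,\qquad\frac\lambda{C\log\mu}\leq h'\leq C\lambda,\qquad\lambda=\mu\ \text{ wherever }h\leq r .
\end{equation}

After a left translation, each disc is centred at $\zeta=0$. Over it, set
$$
\Xi(\zeta,z)=\big(h(|\zeta|)\,\zeta/|\zeta|,\ z\big).
$$
Outside the discs, let $\Xi$ be the identity and $\lambda=1$. This defines a diffeomorphism of $N$. Linear interpolation of $h$ with the identity shows that it is isotopic to the identity.

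\begin{lemma}\label{radial}
The differential $E$ of $\Xi\circ\delta_\mu$ satisfies
$$
EZ=\mu^2Z,\qquad|Ev|\leq C\mu\lambda|v|\ \text{ for horizontal }v,\qquad\|E^{-1}\|\leq\frac{C\log\mu}{\mu\lambda},
$$
where $\lambda$ is evaluated at the image point under $\delta_\mu$.
\end{lemma}

\begin{proof}
Only the discs need attention. We have $D\Xi(Z)=Z$. For horizontal $v$, $D\Xi(v)=Av+c(v)Z$, where $A$ is the differential of the planar map. The singular values of $A$ are $\lambda$ and $h'$. The form $c=\Xi^*\theta-\theta=\frac12(h^2-\varrho^2)\,d\arg\zeta$ has norm at most $C\lambda$. This gives the first two claims. For horizontal $w$,
$$
E^{-1}w=\mu^{-1}A^{-1}w-\mu^{-2}c(A^{-1}w)\,Z .
$$
By \eqref{lambda}, $\|A^{-1}\|\leq C\lambda^{-1}\log\mu$ and $\mu^{-2}\leq C/(\mu\lambda)$. The last claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{plane}}

Consider
$$
T=\delta_\mu\circ\psi\circ\Xi\circ\delta_\mu .
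$$
Conjugating an isotopy of $N$ by $\delta_\mu^{-1}$ gives an isotopy of $N$. So $T=\delta_{\mu^2}\circ(\delta_\mu^{-1}\psi\,\Xi\,\delta_\mu)$ is admissible. By Lemma \ref{radial},
$$
\sigma_-\geq\frac{\mu^2\lambda}{C\log\mu}.
$$

We claim that $\sigma_+\leq C\mu^3\lambda$. For a horizontal unit vector $v$, $|DT(v)|\leq C\mu^2|Ev|\leq C\mu^3\lambda$. Next, $DT(Z)=\mu^2D\delta_\mu D\psi(Z)$, and there are two cases.
\begin{itemize}
\item If $\Xi(\delta_\mu p)$ lies outside the tubes of radius $r$, then $D\psi(Z)$ is horizontal by Lemma \ref{tubes}. So $|DT(Z)|\leq C\mu^3$.
\item Otherwise $\lambda=\mu$ by \eqref{lambda}. So $|DT(Z)|\leq C\mu^4=C\mu^3\lambda$.
\end{itemize}
Since $\lambda\geq1/C$, the claim is proven.

At every point, we thus have
$$
\sigma_+\leq C\mu\log\mu\cdot\sigma_-\qquad\text{and}\qquad\sigma_-\geq\frac{\mu^2}{C\log\mu}.
$$
Given $b>\frac32$, it follows that $T$ is $b$-pinched for large $\mu$. Proposition \ref{telescope} provides the metrics, and Proposition \ref{lower} shows that $\frac32$ cannot be lowered.\qed

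\end{document}
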